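\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\holim}{\operatornamewithlimits{holim}}
\newcommand{\hocolim}{\operatornamewithlimits{hocolim}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\bImm}{\overline{\mathrm{Imm}}}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\title{Convergence and delooping for multisingularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

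\begin{abstract}
We prove a convergence theorem for the Goodwillie-Weiss tower of a space of smooth maps avoiding a multisingularity. It applies whenever each new singular configuration imposes at least two conditions. We deduce an analogue of Sinha's theorem for the multiplicative bimodules of non-$r$-overlapping discs: the Ducoulombier-Turchin deloopings are deloopings of actual spaces of long immersions, even in codimension two. We also prove convergence for homotopy string links in dimension at least four, and for link maps in a metastable range.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our aim is to give a geometric meaning to delooping theorems for multiplicative bimodules, by proving the convergence theorem on which such a meaning depends.

Turchin \cite{turchin} and Dwyer and Hess \cite{dwyerhess} showed that the totalization of a reduced multiplicative operad is a double loop space. Half of their argument applies to any bimodule $X$ over $Ass$ which receives a map from $Ass$ and has $X_0$ contractible. It gives
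\begin{equation}\label{eqbimod}
\Omega \Map_{\mathrm{Bimod}}(Ass,X) \sim \mathrm{Tot}(X^\bullet).
\end{equation}
Using the methods of \cite{batanindeleger}, De Leger and Grego \cite{delegergrego} carried these deloopings along the iterates of the Baez-Dolan plus construction, and reached a triple delooping for hyperoperads. They asked for geometric interpretations in the style of Sinha's theorem on long knots \cite{sinha}, and for a link with the higher dimensional deloopings of Ducoulombier and Turchin \cite{ducoulombierturchin}.

Sinha's theorem rests on two facts. The totalization is the limit $T_\infty$ of a Taylor tower, and this tower converges to the space of long knots. For the little discs operads, convergence is a theorem of Goodwillie, Klein and Weiss \cite{goodwillieklein,goodwillieweiss}. For bimodules which are not operads, the first fact is available but the second has been missing.

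The basic example is the space $\mathcal{B}_n^{(r)}$ of configurations of little $n$-discs no $r$ of which overlap \cite{dobrinskayaturchin}. It is a multiplicative bimodule over the little $m$-discs operad $\mathcal{B}_m$ for $m \leq n$. An \emph{$r$-immersion} is an immersion without $r$-fold points. Let $\bImm^{(r)}_\partial(D^m,D^n)$ be the space of long $r$-immersions modulo immersions. It is proved in \cite{ducoulombierturchin} that
\begin{equation}\label{eqdt}
T_\infty \bImm^{(r)}_\partial(D^m,D^n) \sim \Omega^m \Map_{\mathrm{Bimod}_{\mathcal{B}_m}}\big(\mathcal{B}_m,\mathcal{B}_n^{(r)}\big).
\end{equation}
We will remove the symbol $T_\infty$ from this formula whenever
\begin{equation}\label{eqrange}
n-m \geq 2 \quad\text{and}\quad (r-1)n-rm \geq 2.
\end{equation}
This covers every $r \geq 3$ for curves in dimension $n \geq 3$ and for surfaces in dimension $n \geq 4$. For fixed $m$ and $n$ with $n-m\geq 2$, it covers all but finitely many $r$.

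Our main result, Theorem \ref{thmmain}, is more general. It concerns maps between arbitrary manifolds, with compact source, which avoid a prescribed condition on their jets at several points. Suppose that each singular configuration which brings in a new point raises the codimension by at least two. Let $\bar F(M)$ be the space of such maps modulo the ambient space of maps. Then
\[
T_\infty \bar F(M) \sim \Z_\infty \bar F(M),
\]
where $\Z_\infty$ is the Bousfield-Kan completion. The completion can be dropped for long objects. It can also be dropped when the first singularity has codimension at least three, and then we get an explicit rate of convergence.

As far as we know, convergence was not known for $r$-immersions with $r \geq 3$, nor for link maps. The first stages of the tower for $r$-immersions were analysed in \cite{ssv}. Arone and \v{S}ar\v{c}evi\'c \cite{aronesarcevic} proved that the layers of the homological tower become highly connected in the range \eqref{eqrange}, without identifying its limit. For link maps, Goodwillie and Munson \cite{goodwilliemunson} estimated the connectivity of the linear approximation. Munson and Voli\'c \cite{munsonvolic} built multi-cosimplicial models of the tower for homotopy string links. For singularities at a single point, our hypothesis is that of Vassiliev's $h$-principle \cite{vassiliev}, see also \cite{kupers}.

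Several ideas in the proof have precedents. Homological estimates by general position are due to Vassiliev \cite{vassiliev} and, for the embedding tower, to Weiss \cite{weisshomology}. Combining general position with the Blakers-Massey theorem is the method of \cite{goodwilliemunson}. Pushing cubical estimates through the Bousfield-Kan resolution is an idea of Dundas \cite{dundas}. The ingredient we add is a way to balance the codimension of an arbitrary pattern of overlapping singularities against the connectivity of a simplicial complex.

In Section \ref{secprelim}, we recall what we need about cubes and Taylor towers. In Section \ref{secmulti}, we introduce \emph{thin} multisingularities. In Section \ref{secconv}, we prove the convergence theorem. In Section \ref{secdeloop}, we deduce the deloopings, and the convergence for homotopy string links in dimension at least four. We end with Theorem \ref{thmlink}, which goes beyond general position: the tower for link maps $P^p \amalg Q^q \to \R^n$ converges if $p \leq n-4$ and $p+2q \leq 2n-5$.

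Two problems remain untouched. We do not treat $r$-immersions with $(r-1)n-rm \leq 1$, where for $r=2$ one needs the full strength of \cite{goodwillieklein}. We also do not identify the homotopy limit over planar trees which appears in \cite{delegergrego}.

\section{Preliminaries}\label{secprelim}

\subsection{Cubical diagrams}

We write $[t]=\{1,\ldots,t\}$. A \emph{$t$-cube} is a functor $S \mapsto X_S$ from the subsets of $[t]$ to spaces. It is \emph{$c$-cartesian} if $X_\varnothing \to \holim_{S \neq \varnothing} X_S$ is $c$-connected. It is \emph{$c$-cocartesian} if $\hocolim_{S \neq [t]} X_S \to X_{[t]}$ is $c$-connected.

We write $H_*(X)$ for the homology of the total cofibre of the cube of singular chains. If $X$ is $c$-cocartesian, then $H_j(X)=0$ for $j \leq c$. The converse holds when all the $X_S$ are simply connected, by the theorems of van Kampen and Whitehead.

\begin{theorem}[{\cite[Theorems 2.5 and 2.6]{goodwillie}}]\label{thmbm}
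Let $X$ be a $t$-cube and $c(T) \in \Z \cup \{\infty\}$ a non-decreasing function of the non-empty subsets $T \subset [t]$. Let $\mu$ be the minimum of $\sum_\alpha c(T_\alpha)$ over the partitions $\{T_\alpha\}$ of $[t]$.
\begin{enumerate}
\item If each face in the direction $T$ is $c(T)$-cocartesian, for all $T$, then $X$ is $(\mu+1-t)$-cartesian.
\item If each face in the direction $T$ is $c(T)$-cartesian, for all $T$, then $X$ is $(\mu+t-1)$-cocartesian.
\end{enumerate}
\end{theorem}

\subsection{Bousfield-Kan completion}

For a pointed space $X$, let $\Z X$ be the reduced free simplicial abelian group on its singular set, so that $\pi_* \Z X = \tilde H_*(X)$. The completion $\Z_\infty X$ is the homotopy limit of the cosimplicial space $[s] \mapsto \Z^{s+1}X$. The map $X \to \Z_\infty X$ is a weak equivalence if $X$ is nilpotent \cite[Chapter V]{bousfieldkan}. This is the case if $X$ is simply connected, or a connected $H$-space.

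\subsection{The Taylor tower}

Let $M$ be a compact manifold. Its boundary may be empty and its components may have different dimensions. For a finite subset $T \subset M$, we put $\dim T=\sum_{x \in T} \dim_x M$. Let $\cD$ be the identity component of the group of diffeomorphisms of $M$ which agree with the identity to infinite order along $\partial M$.

\begin{definition}
An inclusion $K \subset K'$ of compact subsets containing $\partial M$ is a \emph{collapse} if, for each neighbourhood $O$ of $K$, there is a path $h_s$ in $\cD$ with
\[
h_0=\mathrm{id}, \qquad h_s(K) \subset K, \qquad h_s(K') \subset K', \qquad h_1(K') \subset O.
\]
An \emph{invariant functor} is a contravariant functor from the compact subsets containing $\partial M$ to spaces, which sends collapses to weak equivalences.
\end{definition}

We extend an invariant functor $G$ to the open sets $U \supset \partial M$ by $G(U)=\holim_{K \subset U} G(K)$. If $U$ is the interior of a compact submanifold $K$ of codimension zero, possibly with corners, then $G(K) \sim G(U)$.

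Let $\cO_k$ be the poset of open sets which consist of an open collar of $\partial M$ and at most $k$ disjoint open discs. If $U \in \cO_k$ and $E$ has one point in each disc, then $G(U) \sim G(\partial M \cup E)$. So $G$ inverts isotopy equivalences in $\cO_k$. The Taylor tower is
\[
T_kG(W)=\holim_{U \in \cO_k,\ U \subset W} G(U), \qquad T_\infty G=\holim_k T_kG.
\]
We need three results of Weiss \cite[Sections 6 and 8--10]{weiss}.
\begin{itemize}
\item[(W1)] The map $G(U) \to T_kG(U)$ is a weak equivalence for $U \in \cO_k$.
\item[(W2)] If $t>k$ and $A_1,\ldots,A_t$ are disjoint closed subsets of $W$ which miss $\partial M$, then the cube $S \mapsto T_kG(W \setminus \bigcup_{i \in S} A_i)$ is cartesian.
\item[(W3)] Given a base point in $G(M)$, the fibre of $T_tG(M) \to T_{t-1}G(M)$ is a space of sections over the manifold of $t$-element subsets $E$ of the interior, trivialised near the diagonals and the boundary. The fibre over $E$ is the total fibre of the cube $S \mapsto G(\partial M \cup (E \setminus S))$.
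\end{itemize}

\begin{definition}
Let $L \supset \partial M$ be compact and let $A_1,\ldots,A_t$ be pairwise disjoint compact sets. Put $K_S=L \cup \bigcup_{i \notin S} A_i$. We call $S \mapsto G(K_S)$ a \emph{disjunction cube} of $G$. It is \emph{regular} if $L$ and the $A_i$ are subcomplexes of some triangulation of $M$.
\end{definition}

Every face of a disjunction cube is again a disjunction cube. The next lemma is a qualitative variant of \cite[Theorem 2.3]{goodwillieweiss}.

\begin{lemma}\label{lemcriterion}
Let $G$ be an invariant functor. Assume that its regular disjunction $t$-cubes are $c_t$-cartesian, where $c_t$ tends to infinity. Then $G(M) \to T_\infty G(M)$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $K \subset M$ be obtained from a collar of $\partial M$ by attaching handles of index at most $q$, in order of increasing index. Let $W$ be its interior. We prove by induction on $q$ that $G(W) \sim T_\infty G(W)$. For $q=0$, this is (W1).

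Let $q>0$. Choose an infinite sequence of disjoint closed discs $B_1,B_2,\ldots$ in the interior of $D^q$. Let $A_i$ be the union, over all the $q$-handles $D^q \times D^{q'}$, of the sets $B_i \times D^{q'}$. For a finite set $S$ of indices, put $W_S=W \setminus \bigcup_{i \in S} A_i$. If $S$ is non-empty, $W_S$ is the interior of a handlebody with handles of index less than $q$. Write
\[
P_t(G)=\holim_{\varnothing \neq S \subset [t]} G(W_S).
\]
By induction, $P_t(G) \sim P_t(T_\infty G)$. By assumption, $G(W) \to P_t(G)$ is $c_t$-connected, so $G(W) \sim \holim_t P_t(G)$. By (W2), we also have $T_kG(W) \sim \holim_t P_t(T_kG)$ for every $k$. Taking the limit over $k$ gives $T_\infty G(W) \sim \holim_t P_t(T_\infty G)$, and the claim follows.
\end{proof}

\section{Multisingularities}\label{secmulti}

\subsection{Thin multisingularities}

Let $N$ be an $n$-manifold. Let $f_0: M \to N$ be a smooth map, transverse to $\partial N$, with $f_0^{-1}(\partial N)=\partial M$. Consider the space of smooth maps $f$ which agree with $f_0$ to infinite order along $\partial M$ and satisfy $f^{-1}(\partial N)=\partial M$. We fix an open $\cD$-invariant subset $\cX$ of this space, containing $f_0$. In our applications, $\cX$ consists of all such maps or of all such immersions.

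Fix an order of jets. For a finite set $T$ of interior points of $M$, let $J_T$ be the product over $x \in T$ of the manifolds of jets at $x$ of maps to the interior of $N$.

\begin{definition}
A \emph{multisingularity of size $R$} is a $\cD$-invariant family of subsets $\Sigma_T \subset J_T$, for $1 \leq |T| \leq R$, with $\Sigma_T$ empty when $\dim T=0$. A set $T$ is \emph{forbidden} for $f \in \cX$ if the jets of $f$ at $T$ belong to $\Sigma_T$. We require that
\[
C=\big\{(f,x_1,\ldots,x_R) \ \big|\ \{x_1,\ldots,x_R\} \text{ contains a set which is forbidden for } f\big\}
\]
be closed in $\cX \times M^R$.
\end{definition}

For $K$ compact, let $F(K) \subset \cX$ be the space of maps with no forbidden set in $K$. Let $\bar F(K)$ be the space of paths in $\cX$ which start at $f_0$ and end in $F(K)$. It is the homotopy fibre of $F(K) \to \cX$.

\begin{definition}
A sequence of sets $(\tau_1,\ldots,\tau_i)$ is \emph{irredundant} if each $\tau_a$ has an element which belongs to none of the earlier sets.

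Let $d \geq 2$. A multisingularity is \emph{$d$-thin} if the following holds for every irredundant sequence $(\tau_1,\ldots,\tau_i)$, $i\geq 1$, with union $T$. The elements of $J_T$ which restrict to an element of $\Sigma_{\tau_a}$ for every $a$ lie in a countable union of submanifolds of codimension at least
\[
\dim T+d+2(i-1).
\]
\end{definition}

In other words, the first singularity imposes $d$ conditions on a map, and each further one imposes two more, provided it involves a new point.

\subsection{Multiple points}

\begin{lemma}\label{lemmultiple}
Suppose that, for some sets $T$ which we call admissible, $\Sigma_T$ consists of the jets whose target points all coincide, and that $\Sigma_T$ is empty otherwise. Assume that $n-\dim_x M \geq 2$ for all $x$, and that $n(|T|-1)-\dim T \geq d$ for all admissible $T$. Then $\Sigma$ is $d$-thin.
\end{lemma}

\begin{proof}
Let $(\tau_1,\ldots,\tau_i)$ be an irredundant sequence of admissible sets, and put $T_a=\tau_1 \cup \ldots \cup \tau_a$. Let $\gamma_a$ be the number of classes of the equivalence relation on $T_a$ generated by $\tau_1,\ldots,\tau_a$. The locus in $J_{T_a}$ is a submanifold of codimension $n(|T_a|-\gamma_a)$. Put
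\[
\delta_a=n(|T_a|-\gamma_a)-\dim T_a.
\]
Then $\delta_1 \geq d$. If $\tau_a$ is disjoint from $T_{a-1}$, then $\delta_a \geq \delta_{a-1}+d$. Otherwise $\gamma_a \leq \gamma_{a-1}$, and each new point $x$ contributes $n-\dim_xM \geq 2$. There is at least one new point. Hence $\delta_i \geq d+2(i-1)$.
\end{proof}

\begin{example}\label{eximm}
Let $M$ have dimension $m \geq 1$ and let $\cX$ consist of immersions. Declare all $r$-element sets admissible, and assume that $f_0$ has no $r$-fold point on $\partial M$. Then $F(M)$ is the space of $r$-immersions.

The set $C$ is closed. Indeed, the points of a forbidden set cannot collide in the limit, because maps close to a given immersion are uniformly locally injective. They cannot reach $\partial M$ either, since they would then all reach it and give an $r$-fold point of $f_0$. If $n-m \geq 2$, this multisingularity is $d$-thin for $2 \leq d \leq (r-1)n-rm$.
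\end{example}

\begin{example}\label{exlink}
Let $M=M_1 \amalg \ldots \amalg M_s$, where $M_j$ has dimension $m_j$ and at most one $m_j$ is zero. Let $\cX$ consist of all maps. Declare admissible the pairs of points which lie in two different $M_j$, and assume that the sets $f_0(\partial M_j)$ are disjoint. Then $F(M)$ is the space of \emph{link maps}. The set $C$ is closed as before, and the multisingularity is $d$-thin if $n-m_j-m_k \geq d$ for all $j \neq k$.
\end{example}

\subsection{General position}

From now on, $\Sigma$ is a $d$-thin multisingularity of size $R$.

\begin{lemma}\label{lemgenpos}
Let $O \subset \cX$ be open, $W \subset O$ closed in $O$, and $E$ a finite set of interior points. Assume that each $f \in W$ has an irredundant sequence $(\tau_1,\ldots,\tau_i)$ of forbidden sets, with union $T$, such that
\[
d+2(i-1)+\dim(E \cap T) \geq e.
\]
Then the pair $(O,O \setminus W)$ is $(e-1)$-connected.
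\end{lemma}

\begin{proof}
Let $\varphi: (D^j,\partial D^j) \to (O,O \setminus W)$ with $j<e$. Both sets are open, so any small perturbation of $\varphi$ is homotopic to $\varphi$ as a map of pairs.

The \emph{type} of a sequence records the pattern of the subsets $\tau_a \subset T$, the component of $M$ containing each point of $T$, and which points of $T$ are which points of $E$. There are countably many types. For a given type, the possible configurations $T$ form a manifold $Y$ of dimension $\dim T-\dim(E \cap T)$, and the $J_T$ form a bundle $J$ over $Y$.

Smooth families of elements of $\cD$ trivialise this bundle locally, together with the subsets defined by $\Sigma$. So the jets which make all the $\tau_a$ forbidden lie in countably many submanifolds of $J$. For the types in the statement, their codimension is at least $\dim Y+e$, which exceeds $\dim(D^j \times Y)$. By multijet transversality \cite[Chapter II]{gg}, with parameters in $D^j$, a small smooth perturbation of $\varphi$ has a jet map $D^j \times Y \to J$ which misses all of them, for all these types. This perturbation lands in $O \setminus W$.
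\end{proof}

\begin{lemma}\label{lembasic}
The sets $F(K)$ are open in $\cX$, and $F$ and $\bar F$ are invariant functors. The spaces $\bar F(K)$ are $(d-2)$-connected. If $E$ is finite, $\bar F(\partial M \cup E)$ is simply connected.
\end{lemma}

\begin{proof}
The complement of $F(K)$ is the projection of $C \cap (\cX \times K^R)$. It is closed because $K$ is compact.

Let $K \subset K'$ be a collapse and $\varphi: (D^j,\partial D^j) \to (F(K),F(K'))$. The tuples which appear in $C$ with a member of this family form a compact set disjoint from $K^R$. So there is a neighbourhood $O$ of $K$ in which no member of the family has a forbidden set. Precomposition with the isotopy $h_s$ associated to $O$ deforms $\varphi$, as a map of pairs, into $F(K')$. Hence $F$ is invariant, and so is $\bar F$.

By Lemma \ref{lemgenpos} with $i=1$, the pair $(\cX,F(K))$ is $(d-1)$-connected. If $K=\partial M \cup E$, a forbidden set $\tau \subset K$ lies in $E$ and has $\dim \tau \geq 1$, so the pair is $d$-connected.
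\end{proof}

In particular $\bar F(M)$ is non-empty. We choose a point in it, which serves as a base point for every $\bar F(K)$.

\section{Convergence}\label{secconv}

\subsection{Statement of the result}

\begin{theorem}\label{thmmain}
Let $\Sigma$ be a $2$-thin multisingularity of size $R$.
\begin{enumerate}
\item The homological tower converges: $\Z\bar F(M) \to T_\infty(\Z \bar F)(M)$ is a weak equivalence.
\item The map $\bar F(M) \to T_\infty \bar F(M)$ is equivalent to the completion map $\bar F(M) \to \Z_\infty \bar F(M)$. In particular, it is a weak equivalence if $\bar F(M)$ is nilpotent.
\item If $\Sigma$ is $3$-thin, then $\bar F(M) \to T_k \bar F(M)$ is $\big(1+\lceil (k+1)/R \rceil\big)$-connected for all $k \geq 0$.
\end{enumerate}
\end{theorem}

We put $\kappa(t)=\lceil t/R \rceil$. This function is non-decreasing, subadditive and unbounded.

\subsection{A combinatorial lemma}

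Let $\cE$ be a family of subsets of a finite set $V$. Let $C(V,\cE)$ be the chain complex whose basis consists of the subsets $I \subset V$ containing no member of $\cE$. The subset $I$ has degree $|I|$ and the differential is the simplicial one. Let $\ell(\cE)$ be the maximal length of an irredundant sequence of members of $\cE$. The following is a form of a standard bound for resolutions of monomial ideals, see \cite{gpw}.

\begin{lemma}\label{lemcomb}
We have $H_j(C(V,\cE))=0$ for $j<|V|-\ell(\cE)$. If $\cE$ does not cover $V$, then $C(V,\cE)$ is acyclic.
\end{lemma}

\begin{proof}
If some $v \in V$ lies in no member of $\cE$, then $I \mapsto I \cup \{v\}$ gives a contraction. This proves the second claim, and the first one when $\cE$ is empty.

We continue by induction on the number of members. If $\varnothing \in \cE$, the complex is zero. Otherwise, pick $e \in \cE$ and put
\[
\cE'=\cE \setminus \{e\}, \qquad \cE''=\{e' \setminus e \mid e' \in \cE'\}.
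\]
The quotient of $C(V,\cE')$ by $C(V,\cE)$ is spanned by those basis elements which contain $e$. It is therefore $C(V \setminus e,\cE'')$, shifted up by $|e|$. We get an exact sequence
\[
H_{j+1-|e|}(C(V \setminus e,\cE'')) \to H_j(C(V,\cE)) \to H_j(C(V,\cE')).
\]
Clearly $\ell(\cE') \leq \ell(\cE)$. An irredundant sequence in $\cE''$ lifts to $\cE'$ and stays irredundant when we put $e$ in front of it, so $\ell(\cE'') \leq \ell(\cE)-1$. By induction, both outer groups vanish for $j<|V|-\ell(\cE)$.
\end{proof}

\subsection{Homology of disjunction cubes}

\begin{lemma}\label{lemhomology}
Let $X$ be a disjunction $t$-cube of $\bar F$. Then
\[
H_j(X)=0 \quad\text{for}\quad j<t+\kappa(t)+d-2.
\]
If each $A_i$ is a single interior point and $E$ is the set of these points, the bound increases by $\dim E$.
\end{lemma}

\begin{proof}
In the general case, we take $E$ to be empty. For $I \subset [t]$, put $K^I=L \cup \bigcup_{i \in I} A_i$. The vertices of $X$ are the spaces $\bar F(K^I)$, and the terminal one is $\bar F(L)$. For a subset $O \subset \cX$, we write $\bar O$ for the space of paths from $f_0$ to $O$.

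To each $f \in F(L)$ we associate the simplicial complex
\[
\Delta_f=\{I \subset [t] \mid f \in F(K^I)\}.
\]
List the complexes which occur as $\Delta_1,\Delta_2,\ldots$, by non-increasing number of simplices. Let $W_a$ be the set of $f$ with $\Delta_f=\Delta_a$, and put $O_a=W_1 \cup \ldots \cup W_a$. For any complex $\Delta$, the condition $\Delta_f \supset \Delta$ is open by Lemma \ref{lembasic}. So each $O_a$ is open and $W_a$ is closed in $O_a$.

We filter the chains of $X$ by the cubes $I \mapsto C_*(\bar F(K^I) \cap \bar O_a)$. The set $W_a$ is contained in $F(K^I)$ if $I \in \Delta_a$, and is disjoint from it otherwise. By excision, the $a$-th quotient is quasi-isomorphic to the cube which has $C_*(\bar O_a,\bar O_{a-1})$ at the vertices $I \in \Delta_a$, with identity maps, and zero elsewhere. Its total cofibre is
\begin{equation}\label{eqquotient}
C_*(\bar O_a,\bar O_{a-1}) \otimes C([t],\cE),
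\end{equation}
where $\cE$ is the family of minimal non-faces of $\Delta_a$. It suffices to prove the bound for \eqref{eqquotient}. By Lemma \ref{lemcomb}, we may assume that $\cE$ covers $[t]$.

Let $f \in W_a$ and $e \in \cE$. Then $f$ has a forbidden set $\tau_e \subset K^e$. Since $e$ is minimal, $\tau_e$ contains a point of $A_i \setminus L$ for every $i \in e$. The $A_i$ are disjoint, so $|e| \leq R$.

Choose an irredundant sequence $(e_1,\ldots,e_\ell)$ in $\cE$ of maximal length $\ell$. It covers $[t]$, since otherwise it could be extended. Hence $\ell \geq \kappa(t)$. If $i \in e_b$ belongs to none of $e_1,\ldots,e_{b-1}$, then a point of $A_i \setminus L$ belongs to none of $K^{e_1},\ldots,K^{e_{b-1}}$. So $(\tau_{e_1},\ldots,\tau_{e_\ell})$ is an irredundant sequence of forbidden sets, and its union contains $E$.

By Lemma \ref{lemgenpos}, the pair $(O_a,O_{a-1})$ is $(d+2\ell-3+\dim E)$-connected. So is $(\bar O_a,\bar O_{a-1})$, which is its pullback along the path fibration. The first factor of \eqref{eqquotient} therefore has homology only in degrees at least $d+2\ell-2+\dim E$. By Lemma \ref{lemcomb}, the second factor has homology only in degrees at least $t-\ell$. The sum of these two numbers is
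\[
t+\ell+d-2+\dim E \geq t+\kappa(t)+d-2+\dim E. \qedhere
\]
\end{proof}

\subsection{From homology to homotopy}

\begin{lemma}\label{lemresolution}
For $s \geq 1$, every disjunction $t$-cube of $\Z^s \bar F$ is $\kappa(t)$-cartesian.
\end{lemma}

\begin{proof}
Say that a pointed functor $G$ has property $(*)$ if $H_j(X)=0$ for $j<t+\kappa(t)$, for all $t \geq 1$ and all disjunction $t$-cubes $X$ of $G$. The functor $\bar F$ has this property by Lemma \ref{lemhomology}.

Assume that $G$ has property $(*)$. The total fibre of a $t$-cube of chain complexes is the $t$-fold desuspension of its total cofibre. So the cube of reduced chains of $X$ has a total fibre whose homology lies in degrees at least $\kappa(t)$. Hence $\Z X$ is $\kappa(t)$-cartesian.

In the same way, each face of $\Z X$ of dimension $u$ is $\kappa(u)$-cartesian. By Theorem \ref{thmbm}(2) and the subadditivity of $\kappa$, the cube $\Z X$ is $(t-1+\kappa(t))$-cocartesian. So $\Z G$ has property $(*)$ again, and we conclude by induction on $s$.
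\end{proof}

\subsection{Proof of convergence}

\begin{proof}[Proof of Theorem \ref{thmmain}]
The functors $\Z^s \bar F$ are invariant. By Lemmas \ref{lemcriterion} and \ref{lemresolution}, the map $\Z^s\bar F(M) \to T_\infty(\Z^s \bar F)(M)$ is a weak equivalence for all $s \geq 1$. The case $s=1$ is (1).

Since $T_\infty$ commutes with homotopy limits, the bottom map of the square
\[
\begin{array}{ccc}
\bar F(M) & \longrightarrow & T_\infty \bar F(M) \\
\downarrow & & \downarrow \\
\Z_\infty \bar F(M) & \longrightarrow & T_\infty(\Z_\infty \bar F)(M)
\end{array}
\]
is a weak equivalence. By Lemma \ref{lembasic}, the spaces $\bar F(\partial M \cup E)$ are simply connected, hence complete. So $\bar F \to \Z_\infty \bar F$ is a weak equivalence on every $\cO_k$, and the right map is a weak equivalence. This proves (2).

Now let $d=3$. All the spaces $\bar F(K)$ are simply connected, so $\bar F(M) \sim T_\infty \bar F(M)$ by (2). Consider the cube of (W3) for a set $E$ with $t$ elements. By Lemma \ref{lemhomology}, its faces in the direction $T \subset E$ are $(|T|+\kappa(|T|)+\dim T)$-cocartesian. By Theorem \ref{thmbm}(1), it is $(1+\kappa(t)+\dim E)$-cartesian.

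The manifold of $t$-element subsets has dimension $\dim E$ at $E$. So the fibre of $T_t\bar F(M) \to T_{t-1}\bar F(M)$ over the base point is $\kappa(t)$-connected. The space $T_0\bar F(M) \sim \bar F(\partial M)$ is contractible. By induction, all the stages are connected and $T_t\bar F(M) \to T_{t-1}\bar F(M)$ is $(1+\kappa(t))$-connected. These numbers tend to infinity, which gives (3).
\end{proof}

\section{Delooping theorems}\label{secdeloop}

\subsection{Immersions without $r$-fold points}

We first compare $\bar F$ with the functors used in the literature. Let $K$ be a compact submanifold of codimension zero whose interior contains $\partial M$. In Examples \ref{eximm} and \ref{exlink}, let $\cX(K)$ be the space of immersions, respectively of maps, defined only on $K$. The restriction $\cX \to \cX(K)$ is a Serre fibration; for immersions this is Smale-Hirsch theory, since $n>m$. Moreover, $F(K)$ is the preimage of the space of $r$-immersions, respectively of link maps, defined on $K$.

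So $\bar F(K)$ is naturally equivalent to the homotopy fibre of the inclusion of the latter space in $\cX(K)$. For $r$-immersions, this fibre is by definition $\bImm^{(r)}_\partial(K,N)$. The two functors agree on $M$ and on all the $\cO_k$, so they have the same tower.

\begin{theorem}\label{thmimm}
Let $M$ be a compact manifold of dimension $m \geq 1$, and let $N$ and the boundary condition be as in Example \ref{eximm}. Assume \eqref{eqrange}. Then the homological tower of $\bImm^{(r)}_\partial(M,N)$ converges and
\[
T_\infty \bImm^{(r)}_\partial(M,N) \sim \Z_\infty \bImm^{(r)}_\partial(M,N).
\]
If moreover $(r-1)n-rm \geq 3$, then for $k \geq 1$ the map
\[
\Imm^{(r)}_\partial(M,N) \to T_k \Imm^{(r)}_\partial(M,N)
\]
is $\big(1+\lceil (k+1)/r \rceil\big)$-connected.
\end{theorem}

\begin{proof}
The first two claims are Theorem \ref{thmmain} for Example \ref{eximm}. The functor of immersions agrees with its approximation $T_k$ for $k \geq 1$. So the last map is a map over $\Imm_\partial(M,N)$, and on the fibres over $f_0$ it is $\bar F(M) \to T_k\bar F(M)$. We apply Theorem \ref{thmmain}(3) to every choice of $f_0$.
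\end{proof}

\begin{corollary}\label{cordeloop}
Assume $m \geq 1$ and \eqref{eqrange}. Then there is a weak equivalence
\[
\bImm^{(r)}_\partial(D^m,D^n) \sim \Omega^m \Map_{\mathrm{Bimod}_{\mathcal{B}_m}}\big(\mathcal{B}_m,\mathcal{B}_n^{(r)}\big).
\]
\end{corollary}

\begin{proof}
Here $f_0$ is the standard inclusion. Take two disjoint small balls in $D^n$ centred on $D^m$. Inserting rescaled copies of two long immersions in them defines a product, and creates no multiple point involving both copies. The same construction applies to paths of immersions. So the left side is an $H$-space. It is connected by Lemma \ref{lembasic}, hence nilpotent. We conclude by Theorem \ref{thmmain}(2) and \eqref{eqdt}.
\end{proof}

\begin{remark}
For $m=1$, the operad $\mathcal{B}_1$ is equivalent to $Ass$ and the corollary is an analogue of Sinha's theorem. For $r \geq 3$ and $n \geq 3$, it identifies the loop space in \eqref{eqbimod}, for the bimodule of non-$r$-overlapping discs, with the space of long curves in $\R^n$ without $r$-fold points, modulo immersions.

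The second inequality in \eqref{eqrange} cannot simply be dropped. For $(m,n,r)=(1,3,2)$, the right side of the corollary is a loop space, whereas classical knots have no inverses for the connected sum.
\end{remark}

\subsection{Homotopy string links}

A \emph{homotopy string link} is a link map from a disjoint union of intervals to $[0,1] \times \R^{n-1}$ which agrees along the boundary with a fixed family of parallel segments.

\begin{corollary}
For $n \geq 4$ and any number of strands, the space of homotopy string links is weakly equivalent to the limit of its Taylor tower.
\end{corollary}

\begin{proof}
Example \ref{exlink} applies with $d=2$. The space $\cX$ is convex, so $F \sim \bar F$. Stacking makes $F(M)$ a connected $H$-space, and we apply Theorem \ref{thmmain}(2).
\end{proof}

The multivariable tower of \cite{munsonvolic} has the same limit, namely the homotopy limit over $\bigcup_k \cO_k$. So the multi-cosimplicial model constructed there computes the actual space of homotopy string links.

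\subsection{Link maps in a metastable range}

Let $P$ and $Q$ be closed manifolds of dimensions $p,q \geq 1$. Theorem \ref{thmmain} shows that the tower of $\Link(P,Q;\R^n)$ converges for $p+q \leq n-3$. In this range all link maps are homotopic. The following result also covers dimensions in which $P$ and $Q$ can link.

\begin{theorem}\label{thmlink}
If $p \leq n-4$ and $p+2q \leq 2n-5$, then
\[
\Link(P,Q;\R^n) \to T_\infty \Link(P,Q;\R^n)
\]
is a weak equivalence.
\end{theorem}

Put $c=\min(n-2,\,2n-2q-3)$. The assumption says that $p \leq c-2$, and it implies $q \leq n-3$. By Nash's theorem, we may assume that $Q$ is a smooth semialgebraic submanifold of a Euclidean space. Our reference for semialgebraic sets is \cite{bcr}. Let $V_u \subset C^\infty(Q,\R^n)$ be the space of polynomial maps of degree less than $2u$. For $g \in V_u$, put $W_g=\R^n \setminus g(Q)$ and define
\[
\alpha_g: W_g \to \Map(Q,S^{n-1}), \qquad \alpha_g(z)(y)=\frac{z-g(y)}{|z-g(y)|}.
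\]

\begin{lemma}\label{lemcomplement}
There is a closed semialgebraic set $V_u' \subset V_u$, of codimension at least $u$, such that $\alpha_g$ is $c$-connected for all $g \notin V_u'$.
\end{lemma}

\begin{proof}
Put $e=\max(2q-n,0)$. Let $D_g$ be the set of $x \in Q$ such that $g(x)=g(y)$ for some $y \neq x$. We take for $V_u'$ the closure of the set of $g$ with $\dim D_g>e$.

Consider the tuples $(g,x_1,y_1,\ldots,x_u,y_u)$ in which the $2u$ points are distinct and $g(x_i)=g(y_i)$. Elements of $V_u$ can take arbitrary values at $2u$ points, so these tuples form a set of dimension at most $\dim V_u+u(2q-n)$.

Suppose that $\dim D_g>e$. On some cell of $D_g$ of dimension more than $e$, we can choose the second point $y=y(x)$ continuously and semialgebraically. If $y$ is constant on an open subset of the cell, so is $g$, and any $2u$ distinct points of that subset give a tuple. Otherwise, the cell has $u$ open subsets which, together with their images under $y$, are pairwise disjoint. In both cases the fibre over $g$ has dimension at least $u(e+1)$. So $V_u'$ has codimension at least $u(e+1)-u(2q-n) \geq u$.

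Now let $g \notin V_u'$. The image $g(Q)$ is the pushout of $Q \leftarrow \overline{D_g} \to g(\overline{D_g})$, and the last two sets have dimension at most $e$. So $g^*: H^j(g(Q)) \to H^j(Q)$ is bijective for $j>e+1$ and surjective for $j=e+1$.

The space $\Map(Q,S^{n-1})$ is $(n-q-2)$-connected. By the Freudenthal theorem, the slant product
\[
\tilde H_i(\Map(Q,S^{n-1})) \to H^{n-1-i}(Q)
\]
is bijective for $i \leq 2n-2q-3$. Its composite with $(\alpha_g)_*$ is the Alexander duality isomorphism $\tilde H_i(W_g) \cong H^{n-1-i}(g(Q))$ followed by $g^*$. Since $n-e-2 \geq c$, the map $(\alpha_g)_*$ is bijective for $i<c$ and surjective for $i=c$. Both spaces are simply connected because $q \leq n-3$, so $\alpha_g$ is $c$-connected.
\end{proof}

For a compact set $K \subset P$, put $G(K)=F(K \amalg Q)$, where $F$ is the functor of Example \ref{exlink}. This is an invariant functor on $P$.

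\begin{lemma}\label{lemlinkcube}
For $t \geq 2$, the regular disjunction $t$-cubes of $G$ are $(t+1)$-cartesian.
\end{lemma}

\begin{proof}
The direction between the images of two points gives a map of cubes
\[
G(K_S) \to \Map(K_S \times Q,S^{n-1}).
\]
The target is cartesian. It therefore suffices to treat the cube $\Phi$ of homotopy fibres over the images of an arbitrary point $b \in \Map(K_\varnothing \times Q,S^{n-1})$.

Each $\Phi_S$ maps to $C^\infty(Q,\R^n)$, and we write $\Phi|_Y$ for the part over a subset $Y$. The space $G(K_S)$ is open in $C^\infty(P,\R^n) \times C^\infty(Q,\R^n)$, and $\Phi_S \to G(K_S)$ is a fibration. As polynomial maps are dense, the homotopy and homology groups of $\Phi_S$ are the colimits of those of $\Phi_S|_{V_u}$. We fix $u \geq 3t$.

Let $g \in V_u \setminus V_u'$. Up to natural weak equivalence, $\Phi_S|_g$ is the space of homotopy lifts of $b: K_S \to \Map(Q,S^{n-1})$ along $\alpha_g$. This is the space of sections over $K_S$ of a fibration with $(c-1)$-connected fibres, and $\dim K_S \leq c-2$. So the cube $\Phi|_g$ has simply connected vertices and $2$-connected edges, and its faces of dimension at least two are cartesian. By Theorem \ref{thmbm}(2), its faces of dimension $j$ are $(3j-1)$-cocartesian.

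By Hardt's triviality theorem, $V_u$ has a finite stratification by smooth cells, compatible with $V_u'$, such that the family $W_g$ is trivial over each cell $Y$. Then $\Phi|_g \to \Phi|_Y$ is a weak equivalence for $g \in Y$.

We filter $V_u$ by open sets, adding the cells in order of decreasing dimension. Since $G(K_S)$ is open in a product, the Thom isomorphism identifies the relative chains at the step $Y$ with the chains of $\Phi|_Y$, shifted up by the codimension of $Y$. For a face of dimension $j$, a cell outside $V_u'$ thus contributes homology only in degrees at least $3j$. A cell in $V_u'$ contributes only in degrees at least $u \geq 3j$. Hence the homology of every $j$-dimensional face of $\Phi$ vanishes in degrees less than $3j$.

Over the simply connected space $V_u \setminus V_u'$, the projection of $\Phi_S$ is a Serre microfibration with simply connected fibres. Such a map is $2$-connected \cite[Proposition 2.6]{grw}. Adding the part over $V_u'$, which has codimension at least three, does not change $\pi_0$ or $\pi_1$. So all the $\Phi_S$ are simply connected, and the $j$-dimensional faces of $\Phi$ are $(3j-1)$-cocartesian. By Theorem \ref{thmbm}(1), $\Phi$ is $(t+1)$-cartesian.
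\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlink}]
The space $T_\infty F(P \amalg Q)$ is the homotopy limit of $F(U \amalg U')$, where $U \subset P$ and $U' \subset Q$ range independently over finite disjoint unions of open discs. Fix $U$ and choose a set $E$ with one point in each of its discs. The functors $F(U \amalg -)$ and $F(E \amalg -)$ on $Q$ are equivalent.

Since $n-q \geq 3$, the multisingularity of link maps on $E \amalg Q$ is $3$-thin. By Theorem \ref{thmmain}, we get $\holim_{U'} F(U \amalg U') \sim F(U \amalg Q)$. Therefore $T_\infty F(P \amalg Q) \sim T_\infty G(P)$. By Lemmas \ref{lemcriterion} and \ref{lemlinkcube}, the last space is equivalent to $G(P)=\Link(P,Q;\R^n)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aronesarcevic}
G.~Arone and F.~\v{S}ar\v{c}evi\'c.
Intrinsic convergence of the homological Taylor tower for $r$-immersions in $\R^n$.
{\em Homology, Homotopy and Applications}, 26, 2024.

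\bibitem{batanindeleger}
M.~Batanin and F.~De~Leger.
Polynomial monads and delooping of mapping spaces.
{\em Journal of Noncommutative Geometry}, 13, 2019.

\bibitem{bcr}
J.~Bochnak, M.~Coste and M.-F.~Roy.
{\em Real algebraic geometry}.
Springer, 1998.

\bibitem{bousfieldkan}
A.~K.~Bousfield and D.~M.~Kan.
{\em Homotopy limits, completions and localizations}.
Lecture Notes in Mathematics 304, Springer, 1972.

\bibitem{delegergrego}
F.~De~Leger and M.~Grego.
Triple delooping for multiplicative hyperoperads.
arXiv:2309.15055, 2023.

\bibitem{dobrinskayaturchin}
N.~Dobrinskaya and V.~Turchin.
Homology of non-$k$-overlapping discs.
{\em Homology, Homotopy and Applications}, 17, 2015.

\bibitem{ducoulombierturchin}
J.~Ducoulombier and V.~Turchin.
Delooping the functor calculus tower.
{\em Proceedings of the London Mathematical Society}, 124, 2022.

\bibitem{dundas}
B.~I.~Dundas.
Relative $K$-theory and topological cyclic homology.
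{\em Acta Mathematica}, 179, 1997.

\bibitem{dwyerhess}
W.~Dwyer and K.~Hess.
Long knots and maps between operads.
{\em Geometry \& Topology}, 16, 2012.

\bibitem{grw}
S.~Galatius and O.~Randal-Williams.
Homological stability for moduli spaces of high dimensional manifolds.~I.
{\em Journal of the American Mathematical Society}, 31, 2018.

\bibitem{gpw}
V.~Gasharov, I.~Peeva and V.~Welker.
The lcm-lattice in monomial resolutions.
{\em Mathematical Research Letters}, 6, 1999.

\bibitem{gg}
M.~Golubitsky and V.~Guillemin.
{\em Stable mappings and their singularities}.
Springer, 1973.

\bibitem{goodwillie}
T.~Goodwillie.
Calculus II: analytic functors.
{\em $K$-Theory}, 5, 1992.

\bibitem{goodwillieklein}
T.~Goodwillie and J.~Klein.
Multiple disjunction for spaces of smooth embeddings.
{\em Journal of Topology}, 8, 2015.

\bibitem{goodwilliemunson}
T.~Goodwillie and B.~Munson.
A stable range description of the space of link maps.
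{\em Algebraic \& Geometric Topology}, 10, 2010.

\bibitem{goodwillieweiss}
T.~Goodwillie and M.~Weiss.
Embeddings from the point of view of immersion theory: part II.
{\em Geometry \& Topology}, 3, 1999.

\bibitem{kupers}
A.~Kupers.
Three applications of delooping to $h$-principles.
{\em Geometriae Dedicata}, 202, 2019.

\bibitem{munsonvolic}
B.~Munson and I.~Voli\'c.
Cosimplicial models for spaces of links.
arXiv:0906.2589, 2009.

\bibitem{ssv}
B.~Schreiner, F.~\v{S}ar\v{c}evi\'c and I.~Voli\'c.
Low stages of the Taylor tower for $r$-immersions.
{\em Involve}, 13, 2020.

\bibitem{sinha}
D.~Sinha.
Operads and knot spaces.
{\em Journal of the American Mathematical Society}, 19, 2006.

\bibitem{turchin}
V.~Turchin.
Delooping totalization of a multiplicative operad.
{\em Journal of Homotopy and Related Structures}, 9, 2014.

\bibitem{vassiliev}
V.~A.~Vassiliev.
{\em Complements of discriminants of smooth maps: topology and applications}.
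American Mathematical Society, 1992.

\bibitem{weiss}
M.~Weiss.
Embeddings from the point of view of immersion theory: part I.
{\em Geometry \& Topology}, 3, 1999.

\bibitem{weisshomology}
M.~Weiss.
Homology of spaces of smooth embeddings.
{\em Quarterly Journal of Mathematics}, 55, 2004.

\end{thebibliography}

\end{document}
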